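\documentclass[11pt,oneside,notitlepage]{amsart}
\usepackage{amssymb}
\newcommand{\Sect}[1]{\bigbreak\centerline{\S.~#1.}\nobreak\bigskip}
\newcommand{\PP}{\mathbf P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}

\begin{document}

\begin{center}
{\Large\bf In every interval of length $k^2\exp(-c(\log\log k)^2)$ there is
an integer divisible by none of $k$ given primes.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

MSC-Class: 11N35; 11N36; 11N13; 11B25

\bigskip

When the multiples of some primes are struck out of a run of consecutive
integers, the number of survivors depends on where the run begins. The two
simplest questions about this number are how large it can be and when it can
be zero. Let $S(x,y,z)$ count the integers $1\le j\le y$ for which $x+j$ has no
prime factor $\le z$. By the Chinese remainder theorem, to allow an arbitrary
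integer $x$ is to remove an arbitrary residue class for each prime. The
classical sieve shows that $S(x,y,\sqrt y)$ is at most about $2y/\log y$, and
that $S(x,y,z)$ is positive while $z$ is below a small constant multiple of
$\sqrt y$. We shall pass both limits. \emph{There is an absolute constant $c>0$
such that, for all large $y$ and all integers $x$,}
\begin{gather}
S(x,y,\sqrt y)\le \frac{2y}{\log y+c(\log\log y)^2},\tag{A}\\
S(x,y,z)\ge \frac{c\,y(\log\log y)^2}{(\log y)^2}
\qquad\text{for } z\le \sqrt y\,\exp\bigl(c(\log\log y)^2\bigr).\tag{B}
\end{gather}
Two theorems follow for every progression $a+qj$ with $(a,q)=1$. The first
sharpens the Brun--Titchmarsh inequality: \emph{if $x\ge0$ and $y/q$ exceeds an
absolute constant, then}
\begin{equation}
\pi(x+y;q,a)-\pi(x;q,a)\le
\frac{2y}{\varphi(q)\bigl(\log(y/q)+c(\log\log(y/q))^2\bigr)}.\tag{C}
\end{equation}
For the second, let $J(k)$ be the least number such that any $J(k)$ consecutive
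terms of any such progression include one that is divisible by none of $k$
arbitrarily given primes. \emph{For all large $k$,}
\begin{equation}
J(k)\le k^2\exp\bigl(-c(\log\log k)^2\bigr).\tag{D}
\end{equation}
In particular $J(k)\ll_A k^2/(\log k)^A$ for every $A$.

The determination of $J(k)$ is the problem on which Legendre wished to rest the
theorem on primes in progressions, and which Dirichlet \cite{Di} reports having
tried and abandoned. Legendre's proposed answer, of order $k\log k$, is too
small, as the work of Westzynthius \cite{We} shows. Jacobsthal asked whether
$J(k)\ll k^2$ (see \cite{Er}). Iwaniec \cite{I1,I2} obtained
$J(k)\ll(k\log k)^2$ from the linear sieve. The closest earlier work is a recent
preprint of OpenAI \cite{O1}, which answers Jacobsthal's question with the bound
$J(k)\ll k^2/(\log\log 3k)^2$; nothing from it is used below. As for (C),
Montgomery and Vaughan \cite{MV} proved it with the constant $5/6$ in place of
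our second term, and Ramar\'e and Schlage-Puchta \cite{RS} reached $3.53$ for
$q=1$. I know of no earlier bound, uniform in $x$, in which this term tends to
infinity. Both questions meet the parity obstruction of the sieve, and Granville
\cite{Gr} showed that exceptional real zeros of $L$-functions would produce
intervals in which the classical bounds are asymptotically attained. Such zeros
have now been excluded \cite{O2,Ke,Gu}, and we use this fact once. It deals,
however, only with residue classes that come from a progression of small
difference, and the difficulty lies with all the others.

We enlarge Selberg's sieve by moduli beyond its usual range and show that the
new remainder terms cancel, however large $x$ may be, unless the residue classes
come from a single fraction. The saving arises because an ordinary integer has
about $\log\log y$ prime factors, each of which contributes a power of $\log y$.
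For this reason the method stops at $(\log\log y)^2$: it lowers neither the
factor $2$ in (A) nor the exponent $2$ in (D). The device of \S.~2, which fixes
a random sample of residues and reads off the others, is modelled on exhaustive
sampling in computer science \cite{AKK}. The counting in \S.~3 is that of
Gallagher's larger sieve \cite{Ga}. The general plan of finding algebraic
structure behind an exceptional sieve is also not new; see \cite{HV}.

We treat consecutive integers first. In \S\S.~1--6 we prove (A) apart from one
exceptional case, in \S\S.~7--8 we deduce (C), (B) and (D), and in \S.~9 we
supply the exceptional case.

\Sect{1}

Let $y$ be large and $x$ any integer. The letter $p$ denotes a prime,
$\omega(m)$ is the number of prime factors of $m$, and $e(t)=\exp(2\pi i t)$.
Implied constants are absolute; in particular no estimate depends on $x$. Put
\begin{gather*}
L=\log y,\quad \lambda=\log L,\quad N=\exp(\lambda^2/400),\quad
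\varepsilon=N^{-1/10},\quad B=N^{1/50},\\
W=\exp(L^{1/10}),\qquad H=\exp(L^{21/100}),\qquad Y=\exp(L^{1/4}).
\end{gather*}
In the list $L,N,W,H,Y,y$, every fixed power of one member is eventually smaller
than the next member.

Let $R=\sqrt y/L$ and $\Delta=R^{-2}$. Let $w$ be the convolution of the
indicator function of $[-y/L,\,y+y/L]$ with the Fej\'er kernel
$\Delta\bigl(\sin(\pi\Delta t)/(\pi\Delta t)\bigr)^2$. Then $w\ge0$ everywhere
and $w\ge1-1/L$ on $[0,y]$. The transform
$\hat w(\theta)=\int w(t)e(t\theta)\,dt$ vanishes for $|\theta|\ge\Delta$, and
\begin{equation}\label{w}
|\hat w(\theta)|\le\hat w(0)=y(1+2/L),\qquad
|\hat w(\theta)-\hat w(\theta')|\ll y^2|\theta-\theta'|.
\end{equation}

Let $\cR$ consist of all squarefree $r\le R$, together with a set $\cR_1$, to be
chosen later, of squarefree integers in $(R,RB]$ with no prime factor above
$\sqrt y$. We form
\[
F(j)=\sum_{r\in\cR}\frac{\mu(r)}{\varphi(r)}
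\sum_{\substack{\alpha\bmod r\\(\alpha,r)=1}}e\Bigl(\frac{\alpha(x+j)}r\Bigr),
\qquad G=\sum_{r\in\cR}\frac1{\varphi(r)}.
\]
The inner sum is a Ramanujan sum. It is real, and equals $\mu(r)$ when
$(x+j,r)=1$. Hence $F(j)=G$ for each $j$ counted by $S(x,y,\sqrt y)$, and
\[
(1-1/L)\,G^2\,S(x,y,\sqrt y)\le\sum_{j\in\mathbb Z}w(j)F(j)^2.
\]
For $r_1,r_2\in\cR$ write $g=(r_1,r_2)$ and $d=[r_1,r_2]$. By Poisson's formula
the right side equals
\begin{equation}\label{poisson}
\sum_{r_1,r_2\in\cR}\frac{\mu(r_1)\mu(r_2)}{\varphi(r_1)\varphi(r_2)}
\sum_{h\in\mathbb Z}\nu(h;r_1,r_2)\,
\hat w\Bigl(\frac hd\Bigr)e\Bigl(\frac{hx}d\Bigr),
\end{equation}
where $\nu(h;r_1,r_2)$ counts the pairs of reduced residues with
$\alpha_1/r_1+\alpha_2/r_2\equiv h/d\pmod1$. Counting prime by prime, we find
that $\nu=0$ unless $(h,d/g)=1$, and that then
\begin{equation}\label{nu}
\nu(h;r_1,r_2)=\prod_{p\mid g,\ p\mid h}(p-1)\prod_{p\mid g,\ p\nmid h}(p-2)\le g.
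\end{equation}
The terms with $h=0$ therefore have $r_1=r_2$ and add up to $\hat w(0)G$. Let
$E$ be the sum of the other terms. In any of these that does not vanish,
\begin{equation}\label{range}
1\le g|h|<r_1r_2/R^2\le B^2,
\end{equation}
so at least one of $r_1,r_2$ lies in $\cR_1$.

Suppose that $\cR_1$ can be chosen so that
\begin{equation}\label{goal}
E\ll y,\qquad \sum_{r\in\cR_1}\frac1{\varphi(r)}\ge c_0\lambda^2
\end{equation}
with an absolute $c_0>0$. Since $\sum_{r\le R}\mu^2(r)/\varphi(r)\ge\log R$, we
then have $G\ge L/2-\lambda+c_0\lambda^2$ and
$S(x,y,\sqrt y)\le(1+O(1/L))\,y/G$. This is (A). The next sections work toward
\eqref{goal}.

\Sect{2}

From here to the end of \S.~6, the letter $n$ denotes a prime in $(N,N^2]$, so
that $\sum 1/n=\log2+o(1)<1$. The letter $m$ denotes a squarefree integer
composed of primes in $(N^2,W]$. We regard $m$ as random, each such prime $p$
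dividing it independently with probability $1/p$. The probability of a given $m$
is
\[
\PP(m)=\frac V{\varphi(m)},\qquad V=\prod_{N^2<p\le W}\Bigl(1-\frac1p\Bigr)\ge\frac1L.
\]
Let $\cM$ be the set of $m$ with
\[
\omega(m)\ge\lambda/20,\qquad \log m\le L^{1/8}.
\]
The mean of $\omega(m)$ is $\lambda/10-\log\log N^2+o(1)$, its variance is no
larger, and the mean of $\log m$ is $O(L^{1/10})$. The inequalities of Chebyshev
and Markov give $\PP(\cM)=1-o(1)$.

By a \emph{weight} we mean any function $\gamma(m,n)$ with $|\gamma|\le1$ which
vanishes for $m\notin\cM$. For a weight $\gamma$ and a real number $z$ put
\[
T_\gamma(z)=\sum_n\frac1n\sum_m\PP(m)\,\gamma(m,n)\,e\Bigl(\frac z{mn}\Bigr).
\]
We shall show that this sum cannot be large at many integers unless they agree
modulo many of the primes $n$. Let $(z_i)_{i\in I}$ be a finite non-empty family
of integers, not necessarily distinct, with $|T_\gamma(z_i)|\ge\varepsilon$ for
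all $i$.

Put $\ell=L^{1/10}$, and produce $m$ in two steps. First form a random product
$D$ by taking each prime $p\in(N^2,W]$ independently with probability $\ell/p$.
Then keep each prime factor of $D$ independently with probability $1/\ell$. The
product of the primes kept has the law $\PP$. Its law $\PP_D$ for a given $D$ is
supported on the divisors of $D$, and
\begin{equation}\label{spread}
\PP_D(m)\le\ell^{-\omega(m)}\le\exp(-\lambda^2/200)=N^{-2}\qquad(m\in\cM).
\end{equation}
Let $T_D$ be the sum $T_\gamma$ with $\PP_D$ in place of $\PP$. Then $|T_D|\le1$,
and $T_\gamma$ is the mean of $T_D$ over $D$.

The mean of $\omega(D)$ is at most $\ell\lambda/10$, so that of
$\exp(\omega(D))$ is at most $\exp(\ell\lambda/5)$. The event
$\omega(D)>\ell\lambda$ thus has probability below $\varepsilon/2$. We can
therefore fix a number
\[
D\le W^{\ell\lambda}=\exp(\lambda L^{1/5})
\]
for which the mean of $|T_D(z_i)|$ over $i\in I$ is at least $\varepsilon/2$.
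At least $\varepsilon|I|/4$ indices have $|T_D(z_i)|\ge\varepsilon/4$. Among them
we find a set $I_1$, with $|I_1|\ge\varepsilon|I|/(4D)$, on which $z_i$ has one
and the same residue $z^*$ modulo $D$.

For an integer $z$ we have $e(z/mn)=e(z\bar n/m)\,e(z\bar m/n)$, where a bar
denotes the inverse modulo the denominator. As $m\mid D$, it follows for
$i\in I_1$ that
\[
T_D(z_i)=\sum_n\frac{f_n(z_i)}n,\qquad
f_n(t)=\sum_m\PP_D(m)\gamma(m,n)\,
e\Bigl(\frac{z^*\bar n}m\Bigr)e\Bigl(\frac{t\bar m}n\Bigr).
\]
The function $f_n$ has period $n$ and does not depend on $i$. By orthogonality
modulo $n$,
\[
\sum_n\frac1n\sum_{t\bmod n}|f_n(t)|^2
\le\sum_{m,m'\in\cM}\PP_D(m)\PP_D(m')\,\#\{n:\ n\mid m-m'\}\le L.
\]
Indeed, the terms $m=m'$ contribute at most $1$ by \eqref{spread}, while a
non-zero difference $m-m'$ is divisible by at most $L^{1/8}$ of the primes $n$.

Let $\sigma_n(t)$ be the proportion of $i\in I_1$ with $z_i\equiv t\pmod n$.
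Cauchy's inequality gives
\[
\frac\varepsilon4\le\sum_n\frac1n\sum_{t\bmod n}\sigma_n(t)|f_n(t)|
\le L^{1/2}\Bigl(\sum_n\frac1n\sum_{t\bmod n}\sigma_n(t)^2\Bigr)^{1/2}.
\]
The last double sum is the mean of $\sum_{n\mid z_i-z_{i'}}1/n$ over
$i,i'\in I_1$, and we have found it to be at least
$\varepsilon^2/(16L)\ge2\varepsilon^3$. Fix $i'=i_0$ so that the mean over $i$ is
at least as large. The quantity averaged never exceeds $1$, so it is at least
$\varepsilon^3$ for at least $\varepsilon^3|I_1|$ indices $i$. Since
$\varepsilon^4/(4D)\ge1/H$, we have proved the following.

\emph{If $|T_\gamma(z_i)|\ge\varepsilon$ for all $i\in I$, there is an
$i_0\in I$ such that at least $|I|/H$ indices $i$ satisfy}
\begin{equation}\label{agree}
\sum_{n\mid z_i-z_{i_0}}\frac1n\ge\varepsilon^3.
\end{equation}

\Sect{3}

We apply this to the integer parts of the numbers $hx/q$, as $q$ varies.

Call a fraction $a/b$, in lowest terms with $1\le b\le y^3$ and $|a|\le y^3$,
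\emph{popular} if
\[
\sum_{n\mid bx-a}\frac1n\ge\frac{\varepsilon^3}2.
\]
A non-zero integer of size at most $2y^6$ is divisible by at most $L$ of the
primes $n$, and their reciprocals sum to at most $L/N$. This applies to the $n$
which divide both $bx-a$ and $b'x-a'$ for two distinct popular fractions, since
they divide $ab'-a'b$. If there were $K=\lceil4\varepsilon^{-3}\rceil$ popular
fractions, inclusion and exclusion would give
\[
\sum_n\frac1n\ge\frac{K\varepsilon^3}2-\frac{K^2L}N>1,
\]
which is false. So there are fewer than $K$ popular fractions, and in particular
fewer than $N$.

Let $\Xi$ be the set of popular fractions with $b\le Y$ and $|a|\le yY$. It
depends only on $x$ and $y$, and may be empty. Call a positive integer
\emph{aligned} if there is an $a/b\in\Xi$ such that all its prime factors above
$Y$ divide $bx-a$. A multiple of a non-aligned integer is non-aligned. We claim:

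\emph{For every weight $\gamma$, every integer $h$ with $0<|h|\le B^2$, and
every $Q$ with $\sqrt y\le Q\le yB^2$, fewer than $Q/H$ non-aligned integers
$q\in(Q,2Q]$ satisfy $|T_\gamma(hx/q)|\ge2\varepsilon$.}

Suppose there are at least $Q/H$ of them. For each, write
\[
hx=qz_q+t_q,\qquad z_q\in\mathbb Z,\quad 0\le t_q<q.
\]
Replacing $hx/q$ by $z_q$ changes $T_\gamma$ by at most $2\pi/N$, so
$|T_\gamma(z_q)|\ge\varepsilon$. By \S.~2 one of these integers, say $q_0$, is
such that \eqref{agree} holds for $z_q-z_{q_0}$ for at least $Q/H^2$ values of
$q$. Now
\[
qq_0(z_q-z_{q_0})=h(q_0-q)\,x-(q_0t_q-qt_{q_0}).
\]
For each such $q\ne q_0$ the fraction
\[
\xi_q=\frac{q_0t_q-qt_{q_0}}{h(q_0-q)}
\]
is therefore popular: its numerator and denominator have size at most $y^3$, and
reduction to lowest terms loses only primes $n$ dividing the denominator, whose
reciprocals sum to at most $L/N$. As there are fewer than $N$ popular fractions,
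$\xi_q$ takes a single value $\xi$ for at least $Q/H^3$ values $q\ne q_0$.

The number $h\xi_q$ is the intercept of the line through $(q_0,t_{q_0})$ and
$(q,t_q)$. Hence the line through $(0,h\xi)$ and $(q_0,t_{q_0})$ contains at
least $Q/H^3+1$ lattice points of the rectangle $[Q,2Q]\times[0,2Q]$. Its
primitive direction vector $(\beta,\alpha)$ must satisfy $1\le\beta\le H^3$ and
$|\alpha|\le2H^3$. Put
\[
b'=\beta h,\qquad a'=\beta t_{q_0}-\alpha q_0.
\]
Then $\xi=a'/b'$, with $|b'|\le B^2H^3\le Y$ and $|a'|\le6QH^3\le yY$. Thus
$\xi\in\Xi$. Moreover
\[
b'x-a'=q_0(\beta z_{q_0}+\alpha).
\]
The common divisor of $a'$ and $b'$ is at most $Y$. So, if $\xi=a/b$ in lowest
terms, every prime factor of $q_0$ above $Y$ divides $bx-a$. This says that
$q_0$ is aligned, contrary to its choice, and the claim is proved.

\Sect{4}

We can now choose the additional moduli. Let $\cU$ be the set of squarefree
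non-aligned integers with no prime factor in $(N,W]$, and let $\cR_1$ be the set
of products
\[
umn\in(R,RB],\qquad u\in\cU,\quad m\in\cM,\quad n\in(N,N^2]\text{ prime}.
\]
These products are squarefree and determine their three factors. As
$u\le RB/N<R$, they have no prime factor above $\sqrt y$. We show that $E\ll y$.

The sum \eqref{poisson} is symmetric in $r_1$ and $r_2$, and so
\[
|E|\le2\sum_{r\in\cR}\frac1{\varphi(r)}
\biggl|\sum_{r_1\in\cR_1}\frac{\mu(r_1)}{\varphi(r_1)}
\sum_{h\ne0}\nu(h;r_1,r)\,\hat w\Bigl(\frac hd\Bigr)e\Bigl(\frac{hx}d\Bigr)\biggr|.
\]
Write $r_1=umn$ and $q=[r,u]$. By \eqref{range} a non-vanishing term has
$g|h|<B^2<N$, so $mn$ is prime to $r$ and to $h$. Consequently $d=qmn$, and by
\eqref{nu} the factor $\nu$ equals $\nu(h;u,r)$, which is independent of $m,n$
and at most $B^2$. The number $q$ is non-aligned, being a multiple of $u$. Since
$qmn>R^2$ and $q\le ru$, it lies in $(\sqrt y,\,yB^2]$.

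Fix $r,u,h$. Apart from the restriction $(mn,r)=1$, the sum over $m$ and $n$ is
$\mu(u)\nu(h;u,r)/\varphi(u)$ times $(4y/V)\,T_\gamma(hx/q)$, with the weight
\begin{equation}\label{gamma}
\gamma(m,n)=\mu(mn)\,\frac n{n-1}\cdot\frac1{4y}\,
\hat w\Bigl(\frac h{qmn}\Bigr)\,
\mathbf 1_{R<umn\le RB}\,\mathbf 1_{m\in\cM}.
\end{equation}
Dropping that restriction costs at most $\sum_{p\mid r,\,p>N}1/p\le L/N$ in
$T_\gamma$.

The weight still depends on $q$ and $u$, but only through their sizes. In
\eqref{gamma}, though not in the argument $hx/q$, replace each of them by the
nearest number of the form $\exp(i/N)$ with $i$ an integer. By \eqref{w} the
value of $\hat w$ changes by $O(y^2\Delta/N)=O(yL^2/N)$. For a given $m$, the
first indicator changes only if $n$ lies within a factor $1+O(1/N)$ of one of two
numbers, and the reciprocals of such integers $n>N$ sum to $O(1/N)$. Thus
$T_\gamma$ changes by $O(L^2/N)$. After this rounding only $O(B^2N^2L^2)$ pairs
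$(h,\gamma)$ occur, which is fewer than $N^3$, and we have
\[
E\ll yLB^2\sum_{0<|h|<B^2}\ \sum_{r,u}\frac1{\varphi(r)\varphi(u)}
\Bigl(|T_\gamma(hx/q)|+\frac{L^2}N\Bigr).
\]
Here $r\in\cR$, $u\in\cU$, $u<R$, and $q=[r,u]$ lies in the range just found.

Call a non-aligned $q\in(\sqrt y,\,yB^2]$ \emph{bad} if
$|T_\gamma(hx/q)|\ge2\varepsilon$ for one of these pairs $(h,\gamma)$. By \S.~3,
applied in $O(L)$ dyadic intervals,
\[
\sum_{q\text{ bad}}\frac1q\ll\frac{LN^3}H.
\]
A squarefree $q$ arises from at most $3^{\omega(q)}$ pairs $(r,u)$, and for each
of them $\varphi(r)\varphi(u)\ge\varphi(q)$. Using $|T_\gamma|\le1$ and Cauchy's
inequality, we see that the bad $q$ contribute to the inner sum
\[
\ll\Bigl(\sum_{q\text{ bad}}\frac1q\Bigr)^{1/2}
\Bigl(\sum_{q\le y^2}\frac{\mu^2(q)\,9^{\omega(q)}q}{\varphi(q)^2}\Bigr)^{1/2}
\ll\Bigl(\frac{LN^3}H\Bigr)^{1/2}L^{9/2}\ll\varepsilon.
\]
The other $q$ contribute $O(L^2\varepsilon)$. Altogether
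\[
E\ll yL^3B^4\varepsilon=yL^3N^{-1/50}\ll y,
\]
which is the first half of \eqref{goal}.

\Sect{5}

Nothing so far has needed more than Mertens' estimates. For the rest we use four
known results, which are gathered here.

I. \emph{The fundamental lemma of the sieve} \cite[Ch.~6]{FI}, in two forms.
First, there is an absolute $\delta_0>0$ such that, for large $X$ and any set
$\mathcal P$ of primes $\le X^{\delta_0}$, the number of squarefree integers in
$(X,2X]$ with no prime factor in $\mathcal P$ is
$\gg X\prod_{p\in\mathcal P}(1-1/p)$. Secondly, if $\log Z/\log Y\to\infty$,
there are numbers $\rho_f$ with $|\rho_f|\le1$, supported on the squarefree
$f\le Z$ composed of primes $\le Y$, such that $\rho_1=1$, such that
$\sum_{f\mid t}\rho_f\ge0$ for every integer $t$, and such that
\[
\sum_f\frac{\rho_f}f=(1+o(1))\prod_{p\le Y}\Bigl(1-\frac1p\Bigr).
\]

II. \emph{The ordinary upper bound sieve} \cite{MV}. There is an absolute
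$C\ge1$ such that, for any prime $p\le y^{3/5}$, at most $Cy/(pL)$ of the
integers $j$ counted by $S(x,y,\sqrt y)$ lie in a given class modulo $p$.

III. \emph{Iwaniec's lower bound in the linear sieve} \cite{I1}; see also
\cite{I2}. Uniformly for $2\le s=\log y/\log z\le3$,
\[
S(x,y,z)\ge\frac{2y\log(s-1)}{L}-O\Bigl(\frac y{L^2}\Bigr).
\]

IV. \emph{The absence of exceptional zeros} \cite{O2}, with further proofs in
\cite{Ke,Gu}. There is an absolute $c'>0$ such that every real zero
$\beta\in(0,1)$ of the $L$-function of a primitive real character of conductor
$M\ge3$ satisfies $(1-\beta)\log M\ge c'$. By the classical argument
\cite[Ch.~20]{Da} it follows that
\[
\pi(X;M,t)=\frac{\operatorname{li}X}{\varphi(M)}
+O\bigl(X\exp(-c''\sqrt{\log X})\bigr)
\]
with an absolute $c''>0$, whenever $(t,M)=1$ and $M\le\exp(\sqrt{\log X})$.

\Sect{6}

The second half of \eqref{goal} requires that there be enough non-aligned
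integers. This can fail, as $x=0$ shows. Put $\eta=1/(4C)$, with $C$ as in II,
and say that we are in the \emph{exceptional case} if some $a/b\in\Xi$ satisfies
\begin{equation}\label{exc}
\sum_{\substack{Y<p\le\sqrt y\\ p\,\nmid\,bx-a}}\frac1p\le\eta.
\end{equation}
We leave that case to \S.~9, and suppose here that it does not occur.

Let $\kappa=\eta/100$. The primes in $(y^{1/2-3\kappa},\sqrt y]$ have reciprocal
sum below $\eta/10$. Consider the primes $p_1\in(y^\kappa,y^{2\kappa}]$. If $p_1$
divides $bx-a$ and $b'x-a'$ for two distinct members of $\Xi$, it divides
$ab'-a'b\neq0$. This happens for only $O(N^2)$ primes $p_1$, which we discard. For
each remaining $p_1$ we can choose a set $\cE(p_1)$ of primes $p_2\ne p_1$ in
$(Y,\,y^{1/2-3\kappa}]$ such that
\[
\frac\eta2\le\sum_{p_2\in\cE(p_1)}\frac1{p_2}\le\eta
\]
and every product $p_1p_2$ is non-aligned. For if $p_1$ divides $bx-a$ for no
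member of $\Xi$, any primes $p_2$ will do. If it does so for exactly one, we take
primes not dividing that $bx-a$, of which there are enough because \eqref{exc}
fails.

Let $\sqrt y/H\le U\le\sqrt y$ and $\delta=\delta_0\kappa/2$. Consider the
products $u=p_1p_2v$ in $(U,2U]$, where $p_2\in\cE(p_1)$ and $v$ is squarefree,
prime to $p_1p_2$, and free of the primes in $(N,W]$ and of the primes
$\le y^\delta$ in $\cE(p_1)$. They all belong to $\cU$. Here $v$ runs over an
interval $(X,2X]$ with $X=U/(p_1p_2)\ge y^{\kappa/2}$. By I there are $\gg XV$
choices for it, since coprimality to $p_1p_2$ excludes only $O(X/Y)$ integers.

Each $u$ arises a bounded number of times. There are at most $1/\kappa$ choices
for $p_1$. Once it is chosen, $p_2$ is either one of the at most $1/\delta$ prime
factors of $u$ above $y^\delta$, or the only prime factor $\le y^\delta$ of $u$
in $\cE(p_1)$. Summing over $p_1$ and $p_2$ we obtain
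\[
\sum_{\substack{u\in\cU\\U<u\le2U}}\frac1{\varphi(u)}\gg V.
\]
For $m\in\cM$ and any $n$, the interval $R/(mn)<u\le RB/(mn)$ contains
$\gg\log B$ disjoint intervals $(U,2U]$ of this kind. Therefore
\[
\sum_{r\in\cR_1}\frac1{\varphi(r)}
\gg\log B\sum_n\frac1n\sum_{m\in\cM}\frac V{\varphi(m)}\gg\log B\gg\lambda^2.
\]
Both parts of \eqref{goal} now hold, and (A) is established outside the
exceptional case.

\Sect{7}

In this section and the next we assume (A) in full, with a constant $c_1$, and
draw the consequences.

Take first a progression with difference $q$. Its terms in $(x,x+y]$ are among
the numbers $a_0+qj$ with $1\le j\le y'=y/q+1$, for a suitable
$a_0\equiv a\pmod q$. Let $\mathcal J$ be the set of those $j$ for which
$a_0+qj$ is a prime above $\sqrt{y'}$. For each $p\le\sqrt{y'}$ not dividing $q$,
the set $\mathcal J$ misses a class modulo $p$. For each $p\le\sqrt{y'}$ dividing
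$q$, remove a class chosen at random, independently. On average a proportion at
least $\varphi(q)/q$ of $\mathcal J$ survives, so this is true for some choice of
the classes. The survivors are counted by $S(x',y',\sqrt{y'})$ for a suitable
integer $x'$. Hence
\[
\pi(x+y;q,a)-\pi(x;q,a)\le
\frac q{\varphi(q)}\cdot\frac{2y'}{\log y'+c_1(\log\log y')^2}+\sqrt{y'}.
\]
For large $y/q$ this gives (C) with any $c\le c_1/2$, q.~e.~d.

\Sect{8}

We turn to the lower bound. Let $c_2=c_1/50$, and put
\[
z_0=2y^{1/3},\qquad z=\sqrt y\,\exp(c_2\lambda^2)=y^\tau,\qquad
\tau=\frac12+\frac{c_2\lambda^2}L.
\]
Classifying the integers $x+j$ by their least prime factor, we have
\[
S(x,y,z)=S(x,y,z_0)-\sum_{z_0<p\le z}S_p,
\]
where $S_p$ counts those whose least prime factor is $p$. The quotients
$(x+j)/p$ lie among at most $y/p+1$ consecutive integers and have no prime factor
below $p$. Since $p>\sqrt{y/p+1}$ and $y^{2/5}\le y/p+1\le y^{2/3}$, inequality
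(A) gives
\[
S_p\le\frac{2y}{p\log(y/p)}-\frac{c_1y\lambda^2}{pL^2}.
\]
By Mertens' estimate the sum of $1/p$ over $z_0<p\le z$ is at least $1/3$, and
\begin{align*}
\sum_{z_0<p\le z}\frac1{p\log(y/p)}
&=\frac1L\int_{1/3}^\tau\frac{dt}{t(1-t)}+O\Bigl(\frac1{L^2}\Bigr)\\
&=\frac{\log2}L+\frac{4c_2\lambda^2}{L^2}+O\Bigl(\frac1{L^2}\Bigr).
\end{align*}
On the other hand III gives $S(x,y,z_0)\ge2y\log2/L-O(y/L^2)$. The principal
terms cancel, and there remains
\[
S(x,y,z)\ge\Bigl(\frac{c_1}3-8c_2-o(1)\Bigr)\frac{y\lambda^2}{L^2}
\ge\frac{c_2\,y\lambda^2}{L^2}.
\]
As $S$ does not increase with $z$, this proves (B).

Now let $k$ primes be given, $k$ being large, together with a progression
$a+qj$ in which $(a,q)=1$. The given primes that divide $q$ divide no term, and
may be ignored. Choose $x$ with $qx\equiv a$ modulo each of the others. Such a
prime divides $a+qj$ exactly when it divides $x+j$. Take
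\[
y=k^2\exp\bigl(-c_2(\log\log k)^2\bigr),
\]
and $z$ as above. Then $y\ge k$, whence
$z\ge k\exp(c_2\lambda^2/2)\ge kL^2$. The given primes above $z$ divide $x+j$ for
at most $k(y/z+1)\le2y/L^2$ values $1\le j\le y$, and this is less than
$S(x,y,z)$. So for some $1\le j\le y$ none of the given primes divides $a+qj$.
This is (D), q.~e.~d.

\Sect{9}

It remains to prove (A) in the exceptional case. We are given coprime integers
$a,b$ with $1\le b\le Y$ and $|a|\le yY$ for which \eqref{exc} holds. The
survivors are now governed by the primes in progressions of small difference,
and we shall find much more than is needed, namely
\begin{equation}\label{last}
S(x,y,\sqrt y)\le\Bigl(\frac54+o(1)\Bigr)\frac yL.
\end{equation}

Let $j$ be a survivor. Then $|bj+a|\le2yY$, and
\[
b(x+j)=(bx-a)+(bj+a).
\]
So no prime $p\in(Y,\sqrt y]$ which divides $bx-a$ can divide $bj+a$. The other
primes in $(Y,\sqrt{2yY}\,]$ have reciprocal sum at most $\eta+o(1)$. By II, at
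most $(1/4+o(1))y/L$ survivors have $bj+a$ divisible by one of them. For the
remaining survivors
\[
|bj+a|=sP,
\]
where $P$ is $1$ or a prime, and $s$ is \emph{smooth}, by which we mean composed
of primes $\le Y$.

Put $Z=\exp(L^{3/10})$ and $V_Y=\prod_{p\le Y}(1-1/p)\asymp L^{-1/4}$. Rankin's
method gives
\begin{equation}\label{rankin}
\sum_{\substack{s>Z\\ s\text{ smooth}}}\frac1s
\le Z^{-1/\log Y}\prod_{p\le Y}\bigl(1-p^{-1+1/\log Y}\bigr)^{-1}\ll L^{-2}.
\end{equation}
If $s>Z^2$, then $bj+a$ has a smooth divisor in $(Z,ZY]$, necessarily prime to
$b$. By \eqref{rankin} this occurs for $O(y/L^2)$ values of $j$. Also
$|bj+a|<y/Z$ for only $O(y/Z)$ values. All other remaining survivors lie in the
set $\mathcal A$ of integers $1\le j\le y$ for which
\[
|bj+a|=sP\ge y/Z,\qquad s\le Z^2\text{ smooth},\quad P\text{ prime}.
\]

We count the $j\in\mathcal A$ with $f\mid x+j$, where $f\le Z$ is smooth. The
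number $bj+a$ then runs over the class of $a-bx$ modulo $bf$, in at most two
intervals of total length $by(1+O(1/Z))$. Let $g=(a-bx,\,bf)$. This is prime to
$b$, so it divides $f$. Let $M=bf/g$, a smooth number not exceeding $YZ$. As
$P\ge y/Z^3$ is prime to $bf$, the congruence $\pm sP\equiv a-bx\pmod{bf}$ holds
exactly when $s=gs'$ with $(s',M)=1$ and $P$ lies in one reduced class modulo
$M$, determined by $s'$ and the sign. Throughout the range
$\log P=L+O(L^{3/10})$. Both $Y$ and $Z$ are $\exp(o(\sqrt L))$, so IV shows that
each $s'$ contributes
\[
\frac{by}{g\,s'\varphi(M)L}\bigl(1+O(L^{-7/10})\bigr).
\]
We sum over the smooth $s'\le Z^2/g$ prime to $M$. Since $Z^2/g\ge Z$, the sum of
their reciprocals is $\varphi(M)/(MV_Y)$ up to a factor $1+O(L^{-2})$, by
\eqref{rankin}. Hence
\[
\#\{j\in\mathcal A:\ f\mid x+j\}=\frac y{f\,V_YL}\bigl(1+O(L^{-7/10})\bigr).
\]

Finally, for a survivor the number $x+j$ has no prime factor $\le Y$. With the
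numbers $\rho_f$ of I, and since $\sum|\rho_f|/f\le1/V_Y$, the number of
survivors in $\mathcal A$ is at most
\[
\sum_f\rho_f\,\#\{j\in\mathcal A:\ f\mid x+j\}
=(1+o(1))\frac yL+O\Bigl(\frac{y}{V_Y^2L^{17/10}}\Bigr)=(1+o(1))\frac yL.
\]
This gives \eqref{last}. Thus (A) holds in every case, and with it (B), (C) and
(D), q.~e.~d.

\begin{thebibliography}{AKK}

\bibitem[AKK]{AKK} S. Arora, D. Karger and M. Karpinski, \emph{Polynomial time
approximation schemes for dense instances of NP-hard problems}, J. Comput.
System Sci. 58 (1999).

\bibitem[Da]{Da} H. Davenport, \emph{Multiplicative Number Theory}, 3rd ed.,
Springer, 2000.

\bibitem[Di]{Di} P. G. Lejeune Dirichlet, \emph{There are infinitely many prime
numbers in all arithmetic progressions with first term and difference coprime},
Abh. K\"onigl. Preuss. Akad. Wiss. (1837), 45--81; translated by R. Stephan, 2008.

\bibitem[Er]{Er} P. Erd\H{o}s, \emph{On the integers relatively prime to $n$ and
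on a number-theoretic function considered by Jacobsthal}, Math. Scand. 10 (1962).

\bibitem[FI]{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer.
Math. Soc., 2010.

\bibitem[Ga]{Ga} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971).

\bibitem[Gr]{Gr} A. Granville, \emph{Sieving intervals and Siegel zeros}, Acta
Arith. 205 (2022).

\bibitem[Gu]{Gu} V. Z. Guo, \emph{An explicit elementary proof of no
Landau--Siegel zeros}, arXiv:2610.30476.

\bibitem[HV]{HV} H. A. Helfgott and A. Venkatesh, \emph{How small must
ill-distributed sets be?}, in Analytic Number Theory: Essays in Honour of Klaus
Roth, Cambridge Univ. Press, 2009.

\bibitem[I1]{I1} H. Iwaniec, \emph{On the error term in the linear sieve}, Acta
Arith. 19 (1971), 1--30.

\bibitem[I2]{I2} H. Iwaniec, \emph{On the problem of Jacobsthal}, Demonstratio
Math. 11 (1978), 225--231.

\bibitem[Ke]{Ke} B. Kerr, \emph{A simpler proof that there are no
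Landau--Siegel zeros}, arXiv:2610.21099.

\bibitem[MV]{MV} H. L. Montgomery and R. C. Vaughan, \emph{The large sieve},
Mathematika 20 (1973), 119--134.

\bibitem[O1]{O1} OpenAI, \emph{A quadratic bound for Jacobsthal's function},
preprint, 25 September 2026, \texttt{github.com/openai/math}.

\bibitem[O2]{O2} OpenAI, \emph{Uniform exclusion of Landau--Siegel zeros},
preprint, 1 October 2026, \texttt{github.com/openai/math}.

\bibitem[RS]{RS} O. Ramar\'e and J.-C. Schlage-Puchta, \emph{Improving on the
Brun--Titchmarsh theorem}, Acta Arith. 131 (2008).

\bibitem[We]{We} E. Westzynthius, \emph{\"Uber die Verteilung der Zahlen, die zu
den $n$ ersten Primzahlen teilerfremd sind}, Comment. Phys.-Math. 5 (1931).

\end{thebibliography}

\end{document}
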